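\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\epsilon}
\newcommand{\La}{\Lambda}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\fd}{\mathfrak d}
\newcommand{\Err}{\operatorname{Err}}

\begin{document}
\title[Billiard flow on nibbled ellipsoids]{Twisting families of translation manifolds and application to the billiard flow on nibbled ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A billiard bounded by confocal quadrics in $\R^d$ has $d-1$ first integrals, the parameters of its caustics. When the table has reflex edges, their level sets are in general not tori. For staircase-shaped planar tables, Fr\k{a}czek proved unique ergodicity for almost every caustic, answering a question of Zorich. We solve the ergodicity problem in all dimensions: on every nibbled ellipsoid the billiard flow is ergodic on each component of almost every level set. As in the plane, the proof rests on the signs and the independence of derivatives of abelian integrals. Recurrence in moduli space is replaced by an ergodicity criterion for families of translation manifolds with curved singular sets.
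\end{abstract}

\section{Billiards on nibbled ellipsoids}
Fix $d\geq2$, put $k=d-1$ and let $0<a_1<\dots<a_d$. Consider the confocal quadrics
\[\mathcal C_\lambda:\qquad \frac{x_1^2}{a_1-\lambda}+\dots+\frac{x_d^2}{a_d-\lambda}=1.\]
Exactly $d$ of them pass through a point off the coordinate hyperplanes. They are mutually orthogonal, and their parameters $\lambda_1<a_1<\lambda_2<\dots<\lambda_d<a_d$ are coordinates in each open orthant. For each open orthant $O$ choose a finite non-empty set $\mathcal B_O$ of vectors $\beta$ with $\beta_1<a_1\leq\beta_2<a_2\leq\dots\leq\beta_d<a_d$. The closure $\mathcal D$ of
\[\bigcup_O\bigcup_{\beta\in\mathcal B_O}\{x\in O:\lambda_i(x)>\beta_i\text{ for }1\leq i\leq d\}\]
will be called a \emph{nibbled ellipsoid}. In each orthant it is a $d$-dimensional staircase with curved steps. For $d=2$ this class contains the nibbled ellipses of \cite{Fr}.

By the theorems of Jacobi and Chasles (see \cite{DR-book}), a generic line is tangent to $k$ quadrics $\mathcal C_{s_1},\dots,\mathcal C_{s_k}$, $s_1<\dots<s_k$. Reflections in $\partial\mathcal D$ preserve these caustics. Let $\mathcal S_s$ be the set of unit vectors with caustics $s=(s_1,\dots,s_k)$. Here vectors based at edges of $\mathcal D$ are removed, and reflected vectors are identified. For almost every $s$ this set is empty or is a $d$-manifold with a natural finite invariant volume.

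\begin{theorem}\label{thm:main}
For every $d\geq2$, every nibbled ellipsoid $\mathcal D\subset\R^d$ and almost every $s$, the billiard flow is ergodic on each connected component of $\mathcal S_s$.
\end{theorem}

Thus almost every trajectory is equidistributed in the component determined by its caustics, and there are no further measurable first integrals.

Planar billiards of this kind were introduced by Dragovi\'c and Radnovi\'c \cite{DR}. Zorich asked whether they are uniquely ergodic for almost every caustic. This was proved for an ellipse with a barrier in \cite{FSU}, and for nibbled ellipses in \cite{Fr}; see also \cite{FRK}. These results are stronger than the case $d=2$ of Theorem~\ref{thm:main}. For $d\geq3$ we know of no earlier ergodicity result for a non-integrable table bounded by confocal quadrics. We do not prove unique ergodicity or minimality for $d\geq3$.

We start from the key idea of \cite{Fr}. Suitably normalized periods move monotonically with the caustic, and a Wronskian argument excludes persistent connections. Both facts extend to all dimensions (Lemmas~\ref{lem:sign} and~\ref{lem:wron}). In \cite{Fr} they are inserted into the recurrence criterion of Minsky and Weiss \cite{MW}. For $d\geq3$ the singular set of $\mathcal S_s$ is curved, and that criterion is unavailable. Most of this paper is devoted to its substitute, Theorem~\ref{thm:crit}.

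Two further ingredients are borrowed. As we recall it, the proof of ergodicity of irrational triangles in \cite{O} combines an energy identity for angular Fourier modes with a second regularization along long orbit segments avoiding the vertices. Identity \eqref{eq:flux} and the test functions in Proposition~\ref{prop:zero} are modelled on these two steps, although no statement of \cite{O} is used. Related identities appear in \cite{GK,PU,JLT}. For a triangle the geometry is fixed and the twist is exactly linear. Here the geometry changes with $s$, the twisting directions rotate, and the twist has a definite sign only along long orbit segments. The argument across scales in Sections~\ref{sec:flux} and~\ref{sec:crit} overcomes these difficulties.

\subsection{Change of variables}\label{sec:change}
Call the entries of the vectors $\beta\in\mathcal B_O$ \emph{marked values}. We say that $s$ is \emph{regular} if $\mathcal S_s\neq\emptyset$ and the $s_j$ differ from one another, from the $a_m$ and from the marked values. Put
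\[\Delta(\lambda)=\prod_{m=1}^d(a_m-\lambda)\prod_{j=1}^k(s_j-\lambda),\qquad B_i=[\max(a_{i-1},s_{i-1}),\min(a_i,s_i)],\]
where $a_0=s_0=-\infty$ and $s_d=+\infty$. For regular $s$ the \emph{bands} $B_1,\dots,B_d$ are disjoint, their union is $\{\Delta\geq0\}$, and each $s_j$ is an end of exactly one band. On $\mathcal S_s$ we have $\lambda_i\in B_i$, and Jacobi's equations \cite{DR-book} read
\begin{equation}\label{eq:jacobi}
\frac{|\dot\lambda_i|}{\sqrt{\Delta(\lambda_i)}}=\frac{2}{\prod_{l\neq i}|\lambda_l-\lambda_i|}.
\end{equation}

The marked values cut the bands into intervals. A bounded one, together with a direction, is a \emph{cell}. The set $\mathcal S_s$ is a finite union of boxes, each given by an orthant and one cell in each band. When $\lambda_i$ reaches the end of its cell, it continues into the next interval or turns back. It turns back at a wall, at a caustic, or at a coordinate hyperplane, where the orthant may change. The other cells are unaffected. The next box depends only on the present box and on $i$, and this rule is invertible and locally constant in $s$. The staircase shape has the following consequence:
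\begin{equation}\label{eq:stairs}
\text{inside a band, $\lambda_i$ turns back only from decreasing to increasing.}
\end{equation}

Let $\tau_i$ be the length along a cell measured by $|d\lambda_i|/\sqrt{\Delta(\lambda_i)}$. Since $d^2\lambda_i/d\tau_i^2=\Delta'(\lambda_i)/2$, the function $\lambda_i$ is smooth in $(\tau_i,s)$. Parametrize each cell by $t_i\in[0,1]$, smoothly in $(t_i,s)$, so that $d\tau_i/dt_i$ is positive and equals $1$ at both ends. For $s$ near a given regular parameter, all boxes become unit cubes with fixed gluings. For a polynomial $q$ put
\[\vartheta[q]=\sum_{i=1}^d(-1)^{i-1}q(\lambda_i)\,d\tau_i.\]
This form is closed and is continuous across facets. By the Vandermonde determinant, a basis of the polynomials of degree $\leq k$ gives a coframe. If $X$ generates the billiard flow, then \eqref{eq:jacobi} and Lagrange interpolation give
\begin{equation}\label{eq:abel}
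\vartheta[q](X)=0\ \text{ if }\deg q<k,\qquad \vartheta[(-\lambda)^k](X)=2.
\end{equation}
So the billiard flow is a translation flow on a family of the following kind.

\section{Translation manifolds}
\begin{definition}\label{def:fam}
Take finitely many copies of $[0,1]^d$. For each $i$, glue the facets $t_i=1$ to the facets $t_i=0$ by translations, according to some permutation of the cubes. Remove all faces of codimension two and call the result $M$. A \emph{smooth family of translation structures} on $M$, indexed by an open set $J\subset\R^k$, consists of closed forms $\vartheta_0^s,\dots,\vartheta_k^s$. Their coefficients are continuous on $M$ and smooth in $(x,s)$ on each closed cube, where the forms are linearly independent. The dual frame is denoted by $X=Y_0,Y_1,\dots,Y_k$. We require all coefficients of $X$ to be positive.
\end{definition}

Local primitives of the $\vartheta^s_l$ form a translation atlas. The flow $\varphi_t=\varphi^s_t$ of $X$ is defined almost everywhere and preserves $m_s=|\vartheta^s_0\wedge\dots\wedge\vartheta^s_k|$. Define functions $c_{jl}$ by
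\[\partial_{s_j}X=\sum_{l=0}^kc_{jl}Y_l.\]
Let $N_r$ be the set of points with at least two coordinates $t_i$ at distance less than $r$ from $\{0,1\}$, and let $M_r=M\setminus N_r$.

\begin{theorem}\label{thm:crit}
Suppose that for some $h,C_0>0$ the following hold.
\begin{itemize}
\item[$(i)$] For all $s\in J$ and $1\leq j,l\leq k$, along every orbit segment of length $t$,
\[\int c_{jj}\geq ht-C_0,\qquad\Big|\int c_{jl}\Big|\leq C_0\quad\text{if }l\neq j.\]
\item[$(ii)$] For $0<r<1\leq T$, the set $Z(r,T)$ of $(x,s)\in N_r\times J$ such that $\varphi_t^sx\in N_r$ for some $C_0r\leq|t|\leq T$ has measure at most $C_0T^{C_0}r^3$.
\end{itemize}
Then for almost every $s\in J$ the flow $\varphi^s$ is ergodic on each component of $M$.
\end{theorem}

The two hypotheses correspond to the bracket condition and the Wronskian condition of \cite{Fr}. The proof ends in Section~\ref{sec:crit}.

The statement is local in $s$. So we shrink $J$ to a ball, and extend the family from it to all $s\in\R^k$, keeping it constant outside a compact set. Fix a compact set $J_0\subset J$. The letter $f$ denotes a real function on $M\times\R^k$ which vanishes for $s\notin J_0$ and satisfies
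\[|f|\leq2,\qquad|Xf|\leq\sigma\leq1.\]
We call $\sigma$ its \emph{source}. Invariant functions have source $0$.

Implied constants never depend on $f$, $\sigma$ or the scales. Integrals and $\langle\cdot,\cdot\rangle$ refer to $dm_s\,ds$. The $L^2$ norm $\|\cdot\|$ is taken over the domain of the function unless a subscript indicates a subset of $M$. The gradient $\nabla$ is taken in the cube coordinates. We use three evident facts. The set $N_r$ has volume $\lesssim r^2$. An orbit meeting $N_r$ stays in $N_{2r}$ for a time $\gtrsim r$. During a unit of time an orbit spends time $\lesssim r$ in $N_r$.

\subsection{Multipliers and smoothing}
All Fourier multipliers act in $s$, at fixed $x$, and so commute with $\nabla$. We use the same letter for a multiplier and its symbol, a function of $\zeta\in\R^k$, whose first and second derivatives are marked by primes. Put
\[\langle\zeta\rangle_R=(R^2+|\zeta|^2)^{1/2},\qquad W_R=R\langle\zeta\rangle_R^{-1}.\]
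A \emph{weight} is a positive multiple of $\langle\zeta\rangle_R^{-\mu}$ with $R\geq1$ and $0\leq\mu\leq3$.

\begin{lemma}\label{lem:mult}
Let $b(s)$ be smooth and constant outside a fixed compact set, and let $W,W_1,W_2$ be weights. Then $\|W(bv)\|\lesssim\|Wv\|$. If $|a'|\leq W_1W_2$, then
\[|\langle[b,a]v,w\rangle|\lesssim\|W_1v\|\,\|W_2w\|.\]
If $|a''|\leq W_1W_2$, the same bound holds for $[b,a]-i\sum_l(\partial_{\zeta_l}a)\circ\partial_{s_l}b$. The constants involve finitely many derivatives of $b$.
\end{lemma}
\begin{proof}
In Fourier variables the three operators have kernel $\hat b(\zeta-\xi)$ multiplied, respectively, by $1$, by $a(\xi)-a(\zeta)$, and by its Taylor remainder. Apply $\langle\xi\rangle_R\leq\langle\zeta\rangle_R(1+|\zeta-\xi|)$ and Young's inequality. The density of $m_s$ is absorbed by the first assertion.
\end{proof}

The scales $\ep$ are small powers of $2$. Write $x+v$ for translation by $v\in\R^d$ in the structure $\vartheta^s$. Put $r=r(\ep)=C_1\ep$, where $C_1$ is a large power of $2$. Then for $x\in M_r$ the flat ball of radius $2\ep$ about $x$ is embedded and lies within distance $r/2$ of $x$.

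Fix a smooth probability density $\phi$ supported in the unit ball, and let $\phi_\ep$ be its rescaling. On $M_r$, let $S_\ep$ be flat convolution with $\phi_{\ep/2}*\phi_{\ep/4}*\cdots$, and put
\[g_\ep=(g_{\ep,j})_{j=1}^k=(Y_jS_\ep f)_{j=1}^k.\]
Then $|g_\ep|\lesssim1/\ep$ and $|Xg_\ep|\lesssim\sigma/\ep$. For $\ep'<\ep$ we have $g_\ep=Pg_{\ep'}$, where $P$ is convolution with $\phi_{\ep/2}*\dots*\phi_{\ep'}$. In cube coordinates, the kernels $P(x,z;s)$ and $\ep\nabla_xP(x,z;s)$ and all their $s$-derivatives are $O(\ep^{-d})$. Indeed, the $s$-derivatives of the flat displacement from $x$ to $z$ are $O(\ep)$. Applying Lemma~\ref{lem:mult} for each pair $(x,z)$ gives
\begin{equation}\label{eq:P}
\|Wg_\ep\|+\ep\|W\nabla g_\ep\|\lesssim\|Wg_{\ep'}\|,\qquad\|[a,P]g_{\ep'}\|\lesssim\|Wg_{\ep'}\|\ \text{ if }|a'|\leq W.
\end{equation}

\begin{lemma}\label{lem:ext}
There are a constant $C_2$ and functions $u_\ep=u_\ep f$ on $M\times\R^k$, linear in $f$, with $|\nabla u_\ep|\lesssim1/\ep$ and $u_\ep=S_\ep f$ on $M_{2r}$. On $N_{2r}$, the function $u_\ep$ depends only on the values of $S_\ep f$ in the shell $\cA_\ep=M_r\cap N_{C_2r}$. For every weight $W$,
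\[\|W\nabla u_\ep\|_{N_{2r}}\lesssim\|W\nabla S_\ep f\|_{\cA_\ep}.\]
\end{lemma}
\begin{proof}
Let $\bar S(x)$ be the average of $S_\ep f$ over $M_r$, with density proportional to $(2dr-\operatorname{dist}(x,\cdot))_+$ in cube coordinates. Interpolate between $\bar S$ on $N_r$ and $S_\ep f$ on $M_{2r}$ by a cutoff with gradient $O(1/r)$. This construction preserves constants and does not involve $s$, so it commutes with $W$. The estimate thus reduces to the Poincar\'e inequality on $M_r$ at scale $r$.

Subdivide $M$ into little cubes of side $r$. It suffices to join any two little cubes of $M_r$ at distance $O(r)$ by a bounded chain of little cubes of $M_r$, consecutive ones sharing a facet. Take such a chain in $M$. Move each member to the nearest little cube of $[r,1-r]^d$ in its unit cube. Wherever the chain crosses a facet of a unit cube, fill the gap with two little cubes.
\end{proof}

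\subsection{Two estimates along orbits}
\begin{lemma}\label{lem:avg}
Let $T\geq1$, and let $\fd$ be bounded on $M_r\times J$ and Lipschitz along orbits. Put
\[E=\int|X\fd|+T^{-1}\int|\fd|+T^{C_0+1}r^2\sup|\fd|.\]
For $1\leq j,l\leq k$ with $j\neq l$ we have $|\int c_{jl}\fd|\lesssim E$. If $\fd\geq0$, then $\int(c_{jj}-h)\fd\geq-CE$.
\end{lemma}
\begin{proof}
Consider maximal orbit segments in $M_r$. Suppose that a point lies on one of length less than $T$. Then it lies in $N_{Cr}$, or its orbit spends time $\gtrsim r$ in $Z(2r,2T)$ during $[-2T,2T]$. By $(ii)$ such points have measure $\lesssim T^{C_0+1}r^2$, and we use the supremum bound on them.

On a segment of length at least $T$ we have $\sup|\fd|\leq T^{-1}\int|\fd|+\int|X\fd|$. Integration by parts and $(i)$ give
\[\Big|\int c_{jl}\fd\Big|\leq C_0\Big(\sup|\fd|+\int|X\fd|\Big).\]
If $\fd\geq0$, apply $(i)$ to each component of $\{\fd>v\}$ and integrate over $v>0$. This bounds $-\int(c_{jj}-h)\fd$ from above by the same quantity. Sum over the segments in a piece of orbit of length $t$, integrate over its initial point, divide by $t$, and let $t\to\infty$.
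\end{proof}

The next lemma controls the energy near the singular set,
\[\Gamma(R,\ep)=\|W_Rg_\ep\|^2_{\cA_\ep}.\]
Its point is that the main term does not grow with the number of scales.

\begin{lemma}\label{lem:germ}
Let $\ep'\geq1/R$, and let $\mathcal V$ be a set of scales in $[\ep_-,\ep_+]$, where $\ep_-\geq2\ep'$. Then
\[\sum_{\ep\in\mathcal V}\Gamma(R,\ep)\lesssim\frac{\|W_Rg_{\ep'}\|^2}{R}+\#\mathcal V\cdot\Big((R\ep_+)^{C_0}\frac{\ep_+^3}{\ep_-^2}+(1+R\sigma)^2\ep_+^2\Big).\]
\end{lemma}
\begin{proof}
The operator $W_R$ is convolution with $w_R(s)=R^kw(Rs)$, where the Bessel kernel $w$ is integrable with all its moments. Put
\[H=|w_R*g_{\ep'}|+\sum_l|(Rs_lw_R)*g_{\ep'}|.\]
Then $\|H\|\lesssim\|W_Rg_{\ep'}\|$. For $\ep\in\mathcal V$ let $G=W_Rg_\ep$, so that $|G|\lesssim1/\ep$. We have
\[XG(x,s)=\int w_R(s-s')(X^s-X^{s'})g_\ep(x,s')\,ds'+O(\sigma/\ep).\]
Substitute $g_\ep=Pg_{\ep'}$ here and in $G$. Expand $X^s-X^{s'}$ to first order, and freeze the kernel of $P$ at $s$. Since $|g_{\ep'}|\lesssim R$, this gives on $M_r$
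\begin{equation}\label{eq:point}
|G(x,s)|+R\ep|XG(x,s)|\lesssim\ep^{-d}\int_{|v|\leq\ep}H(x+v,s)\,dv+1+R\sigma.
\end{equation}

Parameters $s\notin J$ contribute $O(R^{-2})$ to $\Gamma(R,\ep)$, by the first moment of $w$. Put $r_+=4C_2r(\ep_+)$. From $\cA_\ep\times J$ discard $Z(r_+,R\ep_+)$, as well as the points with three coordinates within $Cr_+$ of $\{0,1\}$, for a large $C$. The discarded set contributes $\lesssim(R\ep_+)^{C_0}\ep_+^3\ep_-^{-2}$.

Take a remaining point $x$. During $|t|\leq C_0r_+$ only two of its coordinates approach the integers, and both are monotone. So the times it spends in $N_r$ form an interval not containing $0$. Consequently one of its half-orbits of length $T=R\ep$ stays in $M_r$. By symmetry we treat the points for which this is the forward one. The Cauchy--Schwarz inequality gives
\[|G(x)|^2\lesssim\frac1T\int_0^T\Big(\frac tT\Big)^{1/2}\big(|G|+T|XG|\big)^2(\varphi_tx)\,dt.\]
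Insert \eqref{eq:point} and use $\varphi_tx+v=\varphi_t(x+v)$. The points $x+v$ belong to the set $\cA_\ep^+$ of points of $N_{2C_2r}$ whose orbits avoid $N_{r_+/2}$ during $[C_0r_+,R\ep]$. After summing over $\ep$, the terms containing $H$ are therefore $\lesssim\int\omega H^2$, where
\[\omega(z)=\sum_{\ep\in\mathcal V}\frac1{R\ep}\int_0^{R\ep}\Big(\frac t{R\ep}\Big)^{1/2}\mathbf 1_{\cA_\ep^+}(\varphi_{-t}z)\,dt.\]

Let $t(z)$ be the time elapsed since the last visit of $z$ to $N_{r_+/2}$. All contributing times lie in $[t(z),t(z)+C_0r_+]$. For a given $\ep$ they have measure $\lesssim\ep$. Hence
\[\omega(z)\lesssim\frac1R\sum_{\ep\in\mathcal V:\ R\ep\geq t(z)}\Big(\frac{t(z)+C_0r_+}{R\ep}\Big)^{1/2}\lesssim\frac1R,\]
because the scales are dyadic and $R\ep\geq1$.
\end{proof}

\section{The flux of an almost invariant function}\label{sec:flux}
Let $\chi_1,\dots,\chi_k$ be uniformly bounded, real, odd symbols, and let $K_j=-i\chi_j$. These operators preserve real functions. For $u,w$ Lipschitz in $x$ and vanishing for $s\notin J_0$, define the \emph{flux}
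\[\cF(u,w)=\sum_{j=1}^k\langle Y_ju,[X,K_j]w\rangle,\qquad\cF(u)=\cF(u,u).\]
For each $s$ we have $\int(Y_ju\,Xv-Xu\,Y_jv)\,dm_s=0$ whenever $u,v\in H^1(M)$. For compactly supported functions this follows by integration by parts in the flat charts. Such functions are dense, since faces of codimension two have zero capacity. Taking $v=K_jw$ yields
\begin{equation}\label{eq:flux}
\cF(u,w)=\sum_{j=1}^k\big(\langle Xu,Y_jK_jw\rangle-\langle Y_ju,K_jXw\rangle\big).
\end{equation}
We have $|Xu_\ep|\leq\sigma$ on $M_{2r}$. Thus \eqref{eq:flux} and Lemmas~\ref{lem:mult} and~\ref{lem:ext} give
\begin{align}
|\cF(u_\ep)|&\lesssim1+\sigma/\ep,\label{eq:bounded}\\
|\cF(u_\ep)|&\lesssim\Gamma(R,\ep)+\sigma/\ep\qquad\text{if }|\chi_j|\lesssim W_R^2\text{ for all }j.\label{eq:local}
\end{align}

The twist makes the flux almost positive. Suppose we are given real even symbols $A_j$, a weight $V$ and a number $\rho_0\geq1/\ep$, such that
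\begin{equation}\label{eq:hyp}
V^2\lesssim\rho_0^{-1},\qquad|A_j|+\rho_0|A_j'|\lesssim V,\qquad|\chi_j'|+\rho_0|\chi_j''|\lesssim V^2.
\end{equation}
Put $b_{jl}=\partial_{\zeta_l}\chi_j-\delta_{jl}A_j^2$. Write $g=g_\ep$ and define, with all indices between $1$ and $k$,
\[\cP=\sum_j\|A_jg_j\|^2,\qquad\cG=\sum_j\int c_{jj}(A_jg_j)^2,\qquad\mathcal B=\sum_{j,l,n}\langle g_j,b_{jl}(c_{ln}g_n)\rangle.\]
Let $\check A_j$ be the convolution kernel of $A_j$, and put
\[\kappa=\rho_0^{-1/2}+\sum_j\int|\check A_j(s)|(1+|s|/\ep)\,ds.\]

\begin{proposition}\label{prop:exp}
For $1\leq T\leq\rho_0\ep$ put
\[\Err=T^{-1}\big(\|Vg_{\ep/2}\|^2+\sigma/\ep\big)+T^{C_0+1}\kappa^2.\]
Then $\cF(u_\ep)=\cG+\mathcal B+O(\Err)$ and $\cG\geq h\cP-O(\Err)$.
\end{proposition}
\begin{proof}
The part over $N_{2r}$ of each expression is $O(\rho_0^{-1})$. On $M_{2r}$ apply Lemma~\ref{lem:mult} to the coefficients of $X$. This replaces $[X,K_j]u_\ep$ by
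\[\sum_l(\partial_{\zeta_l}\chi_j)\Big(\sum_{n=0}^kc_{ln}Y_nu_\ep\Big).\]
The remainder and the terms with $n=0$ contribute $\lesssim\rho_0^{-1}(\|Vg\|^2+\sigma/\ep)$. Split $\partial_{\zeta_l}\chi_j=\delta_{jl}A_j^2+b_{jl}$, and commute $A_j$ with $c_{jn}$ and with the density of $m_s$. This costs $O(\rho_0^{-1}\|Vg\|^2)$. Hence
\[\cF(u_\ep)=\sum_{j,n=1}^k\int c_{jn}(A_jg_j)(A_jg_n)+\mathcal B+O(\Err).\]

By the definition of $\kappa$, parameters $s\notin J$ contribute $O(\kappa^2)$ to these integrals and to $\cP$. Also $|A_jg|\lesssim\kappa/\ep$. By Lemma~\ref{lem:mult} and \eqref{eq:P},
\[\|X(A_jg)\|\lesssim(\rho_0\ep)^{-1}\|Vg_{\ep/2}\|+\rho_0^{-1/2}\sigma/\ep.\]
Together with $\|A_jg\|\lesssim\min(\|Vg_{\ep/2}\|,\rho_0^{-1/2}/\ep)$, this gives
\begin{equation}\label{eq:XA}
\|A_jg\|\,\|X(A_jg)\|\lesssim\Err.
\end{equation}
Now apply Lemma~\ref{lem:avg} to $\fd=(A_jg_j)(A_jg_n)$.
\end{proof}

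\subsection{Choice of the symbols}
Fix $\eta>0$, small in terms of $k$ and $C_0$. Implied constants may depend on it. Let $\psi_1$ be smooth and even, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Put $\psi(t)=\int_0^t\psi_1^2$. For a large \emph{level} $\La$ define
\[\rho=\langle\zeta\rangle_\La^{1-\eta},\qquad\chi_j^\La=\psi(\zeta_j/\rho),\qquad A_j=\rho^{-1/2}\psi_1(\zeta_j/\rho),\qquad\La^+=\La^{1/(1-\eta)}.\]
We write $\cF_\La$, $\cP(\La,\ep)$ and $\cG(\La,\ep)$ for the corresponding quantities. The slow growth of $\rho$ has two effects:
\begin{equation}\label{eq:symb}
|b_{jl}|\lesssim|A_j|\,\langle\zeta\rangle_\La^{-(1+\eta)/2},\qquad|\chi_j^{\La^+}-\chi_j^\La|\lesssim W_{\La^+}^2.
\end{equation}
The first bound follows from $b_{jl}=-A_j^2\zeta_j\,\partial_{\zeta_l}\log\rho$. The second follows from boundedness and $|\partial_\La\chi_j^\La|\lesssim\La\langle\zeta\rangle_\La^{-2}$.

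Call $(\La,\ep)$ \emph{admissible} if $\ep\geq\La^{-1+5\eta}$. For such a pair, \eqref{eq:hyp} holds with $V=\rho^{-1/2}$ and $\rho_0=\La^{1-\eta}$. Derivatives of $A_j$ of order $n$ are $O(\rho^{-1/2-n})$. So the kernel of the dyadic piece $\langle\zeta\rangle_\La\asymp R$ is
\[O\big(R^k\rho^{-1/2}(1+\rho|s|)^{-k-2}\big),\qquad\rho=R^{1-\eta}.\]
It follows that $\kappa\lesssim\La^{-1/2+(k+1)\eta}$.

At level $R^+$ we have $A_j^2\geq1/(2R)$ on $|\zeta|\leq R$. Also, we can combine \eqref{eq:P} with $|A_j'|\lesssim\rho_0^{-3/2}$. These two remarks give
\begin{gather}
\|\mathbf 1_{|\zeta|\leq R}\,g_\ep\|^2\lesssim R\,\cP(R^+,\ep),\label{eq:core}\\
\cP(\La,\ep)\lesssim\cP(\La,\ep')+\La^{-3/4}\qquad\text{if }\ep\geq\ep'\geq1/\La.\label{eq:mon}
\end{gather}
For admissible pairs put
\begin{align*}
\cE(\La,\ep)&=\cP(\La,\ep)+\sup_{R\geq\La}\cP(R^+,\ep/2),\\
\mathcal R(\La,\ep)&=\La^{-\eta/2}\big(\cE(\La,\ep)+\sigma/\ep\big)+\La^{-3/4}.
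\end{align*}
Summing \eqref{eq:core} over dyadic $R\geq\La$ gives
\begin{equation}\label{eq:weights}
\begin{gathered}
\|W_\La g_{\ep/2}\|^2\lesssim\La\cE,\qquad\|\langle\zeta\rangle_\La^{-(1+\eta)/2}g_{\ep/2}\|^2\lesssim\La^{-\eta}\cE,\\
\|Vg_{\ep/2}\|^2\lesssim\La^{3\eta}\cE+\La^{-3/4}.
\end{gathered}
\end{equation}
In the last bound we used $\|g_{\ep/2}\|\lesssim\La$ for $|\zeta|>\La^3$.

Take $T=\La^{4\eta}$ in Proposition~\ref{prop:exp}. Then $\Err\lesssim\mathcal R$. By \eqref{eq:symb}, \eqref{eq:weights} and Lemma~\ref{lem:mult},
\[|\mathcal B|\lesssim(\cP+\La^{-3/4})^{1/2}(\La^{-\eta}\cE)^{1/2}\lesssim\mathcal R.\]
We conclude that
\begin{equation}\label{eq:pos}
\cF_\La(u_\ep)=\cG(\La,\ep)+O(\mathcal R),\qquad\cG(\La,\ep)\geq h\cP(\La,\ep)-O(\mathcal R).
\end{equation}

\begin{lemma}\label{lem:apriori}
For admissible pairs, $\cE(\La,\ep)\lesssim1+\sigma/\ep$.
\end{lemma}
\begin{proof}
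Let $p(\ep)$ be the supremum of $\cP(\La,\ep)$ over admissible levels. Trivially $p(\ep)\lesssim\ep^{-2}$. The pairs $(R^+,\ep/2)$ in the definition of $\cE$ are admissible, and $\La\geq1/\ep$. So, for small $\ep$, \eqref{eq:bounded} and \eqref{eq:pos} give
\[p(\ep)\leq C(1+\sigma/\ep)+\tfrac18p(\ep/2).\]
Iterate this inequality.
\end{proof}

\subsection{Passing to a finer scale}
Let $\cW(\La)$ be the set of scales in $[\La^{-1+5\eta},\La^{-1+21\eta/4}]$. It has $\asymp\log\La$ elements. If $\ep\in\cW(\La)$ and $\ep'\in\cW(\La^+)$, then
\begin{equation}\label{eq:ratio}
(\La^+)^{\eta/2}\leq\ep/\ep'\leq(\La^+)^{2\eta}.
\end{equation}
Let $Q(\La)$ be the average of $\cF_\La(u_\ep)$ over $\ep\in\cW(\La)$.

\begin{proposition}\label{prop:step}
If $\ep'\in\cW(\La^+)$ and $\sigma\leq\ep'$, then
\[Q(\La)\leq\cF_{\La^+}(u_{\ep'})+C\,\frac{\cE(\La^+,\ep')+\sigma/\ep'}{\log\La}+C\La^{-3/4}.\]
\end{proposition}
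\begin{proof}
We first raise the level. The flux is linear in the symbols. By \eqref{eq:local} and \eqref{eq:symb},
\[|\cF_\La(u_\ep)-\cF_{\La^+}(u_\ep)|\lesssim\Gamma(\La^+,\ep)+\sigma/\ep.\]
Average over $\ep\in\cW(\La)$ and apply Lemma~\ref{lem:germ} with $R=\La^+$. By \eqref{eq:P} and \eqref{eq:weights}, its main term is $O(\cE(\La^+,\ep'))$ before division by $\#\cW(\La)$. The other terms are $O(\La^{-1+C'\eta})$ per scale, with $C'$ depending only on $C_0$. In view of \eqref{eq:ratio}, the averaged difference is within the stated error.

Next we refine the scale at level $\La^+$. Put $\mathcal R'=\mathcal R(\La^+,\ep')$. By \eqref{eq:mon}, $\mathcal R(\La^+,\ep)\lesssim\mathcal R'$. By \eqref{eq:pos} it thus suffices to prove
\[\cG(\La^+,\ep)\leq\cG(\La^+,\ep')+O(\mathcal R').\]
Let $G=A_jg_{\ep',j}$. By \eqref{eq:P}, replacing $A_jg_{\ep,j}$ by $PG$ costs $O(\mathcal R')$. The function
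\[\fd=P(G^2)-(PG)^2\]
is non-negative on $M_r$, where $r=r(\ep)$. Since $P$ commutes with $X$, \eqref{eq:XA} gives $\int|X\fd|\lesssim\mathcal R'$. Moreover $r^2\sup G^2\lesssim\kappa^2(\ep/\ep')^2$. Parameters outside $J$ again contribute $O(\kappa^2)$. So Lemma~\ref{lem:avg}, with $T=(\La^+)^{4\eta}$, yields $\int c_{jj}\fd\geq-O(\mathcal R')$.

Finally, $c_{jj}$ is Lipschitz, and translations preserve $m_s$. Therefore
\[\int c_{jj}P(G^2)=\int c_{jj}G^2+O(\ep\|G\|^2+r^2\sup G^2)=\int c_{jj}G^2+O(\mathcal R').\]
Summing over $j$ finishes the proof.
\end{proof}

\section{Proof of the ergodicity criterion}\label{sec:crit}
Fix a large $\La_0$ and put $\La_{n+1}=\La_n^+$. Regard $Q_n=Q(\La_n)$ as a quadratic form in $f$, and write $Q_n(\cdot,\cdot)$ for its symmetric polarization. For fixed $n$ it is continuous on $L^2$. Since $\log\La_n$ grows geometrically, Proposition~\ref{prop:step} and Lemma~\ref{lem:apriori} give
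\begin{equation}\label{eq:chain}
Q_n(f)\leq\cF_{\La_N}(u_\ep f)+\delta_n,\qquad\delta_n=C/\log\La_n,
\end{equation}
whenever $n<N$, $\ep\in\cW(\La_N)$ and $f$ has source at most $\ep$.

For invariant $f$ we get $Q_n(f)\leq Q_N(f)+\delta_n$. Together with \eqref{eq:bounded}, this shows that $e(f)=\lim Q_n(f)$ exists. It is a quadratic form on bounded invariant functions, and $|e(f)|\lesssim\|f\|_\infty^2$. On $\{|f|\leq2\}$ it equals $\sup_n(Q_n-\delta_n)$, so it is lower semicontinuous in $L^2$ there.

\begin{proposition}\label{prop:zero}
If $f$ is invariant and $|f|\leq1$, then $e(f)\leq0$.
\end{proposition}
\begin{proof}
Fix $0<c<1$. For large $N$ choose $\ep\in\cW(\La_N)$ with $\cF_{\La_N}(u_\ep f)\leq Q_N(f)$, and put $T=c/\ep$. Let $E$ be the set of points whose orbits stay in $M_{2C_2r}$ during $[-T,T]$. Its complement in $M\times J_0$ has measure $\lesssim Tr\lesssim c$. Define
\[w_N=\frac1{2T}\int_{-T}^T(f\mathbf 1_E)\circ\varphi_t\,dt.\]
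Then $|w_N|\leq1$, $|Xw_N|\leq\ep/c$ and $\|w_N-f\|_{L^1}\lesssim c$. A subsequence converges weakly to an invariant function $w^c$, with $|w^c|\leq1$ and $\|w^c-f\|_{L^1}\lesssim c$.

The function $u_\ep w_N$ vanishes on $N_{2r}$, while $Xu_\ep f$ vanishes on $M_{2r}$. Hence \eqref{eq:flux} bounds both mixed fluxes of these two functions by $Cc^{-1}\ep\|\nabla u_\ep f\|$. This tends to zero. Indeed, the operators $\ep\nabla u_\ep$ are uniformly bounded on $L^2$, and they tend to zero on smooth compactly supported functions. By \eqref{eq:bounded}, both $\cF_{\La_N}(u_\ep w_N)$ and $Q_n(w_N)$ are $O(1/c)$.

For $|t|\leq c$ apply \eqref{eq:chain} to $f+tw_N$, and let $N\to\infty$. We obtain
\[Q_n(f)+2tQ_n(f,w^c)\leq e(f)+Ct^2/c+\delta_n.\]
Letting $n\to\infty$, and then $t\to0$ from both sides, gives $e(f,w^c)=0$.

Thus $e(f+tw^c)\leq e(f)+Ct^2$ for $0<t<1$, with $C$ independent of $c$. Let $c\to0$. Lower semicontinuity gives $(1+t)^2e(f)\leq e(f)+Ct^2$. Divide by $t$ and let $t\to0$.
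\end{proof}

From now on $f$ is invariant and $|f|\leq1$. For dyadic $R$ put
\[I(R)=\|W_Rg_{1/R}\|^2.\]

\begin{lemma}\label{lem:growth}
We have $I(R)\lesssim R^{1/3}$.
\end{lemma}
\begin{proof}
Let $\bar\cP(\La)$ be the average of $\cP(\La,\ep)$ over $\cW(\La)$, and let $\cP^*(\La)=\sup_{R\geq\La}\bar\cP(R)$. This is finite by Lemma~\ref{lem:apriori}. By \eqref{eq:mon} and \eqref{eq:ratio}, the average of $\cE(\La,\ep)$ over $\cW(\La)$ is $\lesssim\cP^*(\La)+\La^{-3/4}$.

Start the sequence of levels at $\La_0=\La$. Average Proposition~\ref{prop:step} over $\ep'$, sum over all steps, and use $e(f)\leq0$. Together with \eqref{eq:pos}, this gives
\[\bar\cP(\La)\lesssim\frac{\cP^*(\La)}{\log\La}+\La^{-3/4}.\]
Taking suprema and absorbing the first term, we get $\cP^*(\La)\lesssim\La^{-3/4}$ for large $\La$.

Given $R$, put $\tilde R=R^{1+6\eta}$. All scales in $\cW(\tilde R^+)$ are at most $1/R$. So \eqref{eq:core} and \eqref{eq:mon} give
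\[\|\mathbf 1_{|\zeta|\leq R}\,g_\ep\|^2\lesssim\tilde R^{1/4}\leq R^{1/3}\qquad\text{for all }\ep\geq1/R.\]
A dyadic summation completes the proof.
\end{proof}

This slow growth improves itself to boundedness.

\begin{lemma}\label{lem:boot}
There is $C$ such that, for every dyadic $L\geq2$ and all large $R$,
\[I(R)\leq CL^{-1}I(L^2R)+C(L).\]
\end{lemma}
\begin{proof}
Put $\ep=1/R$, $\La=LR$, $\La'=L^2R$ and $I'=I(\La')$. Let $\Theta$ be a smooth even cutoff, equal to $1$ for $|\zeta|\leq1$ and to $0$ for $|\zeta|\geq2$. We now use the symbols
\[\chi_j=\psi(\zeta_j/\La)\Theta(\zeta/\La')^2,\qquad A_j=\La^{-1/2}\psi_1(\zeta_j/\La)\Theta(\zeta/\La').\]
Then \eqref{eq:hyp} holds with $\rho_0=\La$ and $V=\La^{-1/2}W_{\La'}$, uniformly in $L$. Moreover $|b_{jl}|\lesssim W_{\La'}^2/\La'$ and $\kappa^2\leq C(L)/\La$.

By \eqref{eq:P}, $\|W_{\La'}g_{\ep/2}\|^2\lesssim I'$. So, with $T=L$, both $\mathcal B$ and $\Err$ are bounded by $CI'/\La'+C(L)/\La$. The same bound holds for $|\cF(u_\ep)|$, by \eqref{eq:local} and Lemma~\ref{lem:germ} with the single scale $\ep$. Proposition~\ref{prop:exp} therefore gives
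\[\|\mathbf 1_{|\zeta|\leq\La}\,g_\ep\|^2\lesssim\La\cP\leq CL^{-1}I'+C(L).\]
For $|\zeta|>\La$ we have $W_R\lesssim L^{-1}W_{\La'}$. So this region contributes $O(L^{-2}I')$ to $I(R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Let $f$ be an invariant indicator function. Fix $L$ with $CL^{-1/3}<1$. Iterating Lemma~\ref{lem:boot} and using Lemma~\ref{lem:growth}, we see that $I(R)$ is bounded. As $R\to\infty$, the functions $g_{1/R,j}$ converge to $Y_jf$ in distributions, while $W_R^{-1}$ converges to the identity on test functions. Hence $Y_jf\in L^2$ for all $j$. Since also $Xf=0$, for almost every $s$ the indicator $f(\cdot,s)$ belongs to $H^1(M)$. It is therefore constant on each component.

Apply this to the superlevel sets of the Birkhoff averages of a countable dense family of functions on $M$. These sets are measurable in $(x,s)$. We obtain ergodicity for almost every $s\in J_0$, and $J_0$ was arbitrary.
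\end{proof}

\section{Ergodicity of the billiard flow on $\mathcal D$ restricted to $\mathcal S_s$}
We return to the notation of Section~\ref{sec:change}. Let $n=(n_i)_{i=1}^d$ be step functions on the bands. For $\deg q<k$ put
\[\Omega(n)[q]=\sum_{i=1}^d(-1)^{i-1}\int_{B_i}\frac{n_i(\lambda)q(\lambda)}{\sqrt{\Delta(\lambda)}}\,d\lambda.\]
Integrate along $\R$ a branch of $q/\sqrt\Delta$ holomorphic in the upper half-plane, and take the real part. This shows that
\begin{equation}\label{eq:null}
\Omega(1,\dots,1)=0.
\end{equation}

A non-zero polynomial of degree less than $k$ cannot vanish in each of $k$ bands. So there is a unique basis $q_1,\dots,q_k$ of such polynomials with
\[(-1)^{i-1}\int_{B_i}\frac{q_l}{\sqrt\Delta}=\delta_{i,l+1}\qquad(2\leq i\leq d).\]
It depends analytically on $s$. By \eqref{eq:null}, the integrals of $q_l/\sqrt\Delta$ over all $d$ bands are constant in $s$.

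The next lemma extends the bracket inequalities of \cite{Fr}. It is a form of Rauch's variational formula. For the frequency map of the ellipsoid itself, compare \cite{DR-ext}.

\begin{lemma}\label{lem:sign}
There are locally constant signs $\varsigma_j$ and continuous functions $\varpi_j(\beta,s)$, defined for $\beta$ inside a band, with $\varsigma_j\varpi_j>0$ and the following property. If $n$ has jumps $m_\beta$ at points $\beta$ independent of $s_j$, then
\[\partial_{s_j}\big(\Omega(n)[q_l]\big)=q_l(s_j)\sum_\beta m_\beta\,\varpi_j(\beta,s).\]
\end{lemma}
\begin{proof}
We have
\[\partial_{s_j}\frac{q_l}{\sqrt\Delta}=\frac{p}{(\lambda-s_j)\sqrt\Delta},\qquad p=(\lambda-s_j)\partial_{s_j}q_l+\tfrac12q_l,\quad\deg p\leq k.\]
Let $B_{i_0}$ be the band ending at $s_j$. The integral of this expression over each of the other $k$ bands vanishes.

Any non-zero polynomial of degree $\leq k$ with this property has a zero $z_i$ inside each $B_i$, $i\neq i_0$. These zeros are simple and there are no others. So such polynomials form a line, spanned by some $p_j$ with $p_j(s_j)=1/2$. Thus $p=q_l(s_j)p_j$.

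Put $z_{i_0}=s_j$ and $F=p_j/((\lambda-s_j)\sqrt\Delta)$. On the bands, $F$ has the sign of a constant multiple of $\prod_{i=1}^d(\lambda-z_i)$. Hence, for a sign $\varsigma_j$ independent of $i$, the function $(-1)^{i-1}F$ has sign $\varsigma_j$ on $B_i$ above $z_i$, and sign $-\varsigma_j$ below it.

It suffices to differentiate the integral from $\beta\in B_i$ to the top of $B_i$. If the top is not $s_j$, we get
\[\varpi_j=(-1)^{i-1}\int_\beta^{\max B_i}F.\]
This has sign $\varsigma_j$, because either $\int_{B_i}F=0$ or $z_i$ is the bottom of $B_i$. If the top is $s_j$, first subtract the constant integral over the whole band. We then get
\[\varpi_j=-(-1)^{i-1}\int_{\inf B_i}^\beta F,\]
which again has sign $\varsigma_j$.
\end{proof}

\begin{lemma}\label{lem:wron}
For almost every regular $s$ the following holds. Let $n\neq0$ be integer-valued, with $n_1=0$ near $-\infty$. Suppose that $n$ jumps only at marked values and at no more than $k-1$ other points. Then $\Omega(n)\neq0$.
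\end{lemma}
\begin{proof}
Up to the positions $y=(y_1,\dots,y_p)$ of the unmarked jumps, there are countably many choices of $n$. Fix one. The map
\[\Phi(y,s)=(\Omega(n)[q_l])_{l=1}^k\]
is analytic. Its derivative in $y_i$ is a non-zero multiple of $(q_l(y_i))_l$, so $\partial_y\Phi$ has rank $p$. Suppose that $\Phi=0$ is solvable for a set of $s$ of positive measure. By the implicit function theorem and analyticity, $\Phi(y(s),s)\equiv0$ on an open set, for some analytic $y(s)$.

Differentiate in $s_1$ and use Lemma~\ref{lem:sign}. We obtain a linear relation between the evaluations at the $p+1\leq k$ distinct points $s_1,y_1,\dots,y_p$. These are independent, so $\partial_{s_1}y=0$. Thus $\Omega(n)=0$ with fixed jumps, while $s_1$ ranges over an interval.

Let $n^*$ be the value of $n$ next to $s_1$. By \eqref{eq:null}, the finite signed measure
\[\nu=\sum_i(-1)^{i-1}(n_i-n^*)\mathbf 1_{B_i}\frac{d\lambda}{\sqrt\Delta}\]
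has total mass zero for all these $s_1$. It vanishes near $s_1$. Repeated differentiation in $s_1$ gives $\int(\lambda-s_1)^{-m}d\nu=0$ for all $m\geq0$. The function $(\lambda-s_1)^{-1}$ is bounded and injective on the support of $\nu$. So $\nu=0$ by the Weierstrass theorem. Hence every $n_i$ equals $n^*$, and $n^*=0$ because $n_1$ vanishes near $-\infty$. This is a contradiction.
\end{proof}

Let $r_l$ be the polynomial of degree less than $k$ with $r_l(s_j)=-\varsigma_j\delta_{lj}$. Put
\[\vartheta_0=\tfrac12\vartheta[(-\lambda)^k],\qquad\vartheta_l=\vartheta[r_l]\quad(1\leq l\leq k).\]
By Section~\ref{sec:change}, near any regular parameter these forms are a family in the sense of Definition~\ref{def:fam}. By \eqref{eq:abel}, its flow is the billiard flow.

\begin{theorem}\label{thm:verify}
Every regular parameter $s^0$ satisfying Lemma~\ref{lem:wron} has a neighbourhood $J$ on which this family satisfies $(i)$ and $(ii)$ of Theorem~\ref{thm:crit}.
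\end{theorem}
\begin{proof}
Start with a small ball $J$ about $s^0$. Take an orbit segment $\gamma$ of length $t$ from $x$ to $x'$, and regard it as a fixed curve in $M$. On each interval of $B_i$, let $n_i$ count how often $\gamma$ leaves a cell over that interval. Let $|n|$ be the total count, so that $|n|+1\asymp t+1$. Let $H_l$ be the primitive of $\vartheta[q_l]$ on each cube that vanishes at its origin. For all $s\in J$,
\begin{equation}\label{eq:dev}
\int_\gamma\vartheta[q_l]=H_l(x',s)-H_l(x,s)+\Omega(n)[q_l].
\end{equation}

By \eqref{eq:stairs}, the jump $m_\beta$ of $n$ is twice the number of reflections at $\beta$, up to $O(1)$. Every oscillation of $\lambda_1$ includes a reflection. Hence Lemma~\ref{lem:sign} gives, throughout $J$,
\begin{equation}\label{eq:drift}
\partial_{s_j}\big(\Omega(n)[q_l]\big)=q_l(s_j)\mu_j,\qquad\varsigma_j\mu_j\geq c|n|-C,
\end{equation}
where $c>0$.

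\textbf{Condition $(i)$.} For $l\geq1$, differentiating $\vartheta_l(X)=0$ gives $c_{jl}=-(\partial_{s_j}\vartheta_l)(X)$. Expand $r_l$ in the basis $q_1,\dots,q_k$. At the parameter of the orbit, the integrals \eqref{eq:dev} vanish, so derivatives of the coefficients do not contribute. Therefore
\[\int_\gamma c_{jl}\,dt=-r_l(s_j)\mu_j+O(1)=\delta_{jl}\varsigma_j\mu_j+O(1).\]
Now $(i)$ follows from \eqref{eq:drift}.

\textbf{Condition $(ii)$.} We may assume that $r$ is small. Let $x,x'\in N_r$ and $C_0r\leq t\leq T$, where $C_0$ is large. Round two coordinates of each endpoint to $0$ or $1$. This gives points $z\in F$ and $z'\in F'$, where $F,F'$ are closed faces of dimension $k-1$. By \eqref{eq:dev}, the smooth $\R^k$-valued map
\[\Phi(z,z',s)=H(z',s)-H(z,s)+(\Omega(n)[q_l])_l\]
satisfies $|\Phi|\lesssim r$. The number of possible \emph{types} $(F,F',n)$ is polynomial in $T$. We claim that, for each of them, uniformly,
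\begin{equation}\label{eq:vol}
\operatorname{vol}\{(z,z',s):|\Phi|\leq Cr\}\lesssim r^k.
\end{equation}

The claim implies $(ii)$. The map $\Phi$ is uniformly Lipschitz in $z'$, and $\dim F'=k-1$. So the pairs $(z,s)$ for which some $z'$ gives $|\Phi|\lesssim r$ have measure $\lesssim r$. The same holds with $z$ and $z'$ exchanged. The two rounded coordinates supply a further factor $r^2$.

Suppose first that $|n|$ is large. The matrix $(q_l(s_j))$ is invertible. So by \eqref{eq:drift}, $\partial_s\Phi$ has an inverse of norm $O(1/|n|)$. The second derivatives in $s$ are $O(|n|)$. Thus, on balls of a fixed radius, $s\mapsto\Phi$ is injective with uniformly Lipschitz inverse. This proves \eqref{eq:vol} for such types.

Finitely many types remain. For them it suffices to show that $\Phi(\cdot,\cdot,s^0)$ is a submersion at each of its zeros. Indeed, \eqref{eq:vol} then follows by compactness after shrinking $J$.

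The partial derivatives in $z$ and $z'$ are non-zero multiples of the vectors $(q_l(\lambda))_l$, where $\lambda$ runs over the free elliptic coordinates of $z$ and $z'$. If they do not span $\R^k$, these coordinates take only $k-1$ values. Since the bands are disjoint, $F$ and $F'$ then have the same free indices, and $\lambda_i(z)=\lambda_i(z')$ for those indices.

In this case $\Phi=(\Omega(\tilde n)[q_l])_l$. Here $\tilde n$ is obtained from $n$ by adding the indicators of the initial parts of the cells of $z'$, and subtracting those of $z$. It has at most $k-1$ unmarked jumps, and $\tilde n_1$ vanishes near $-\infty$. Let $i$ be a rounded index. The sum of the values of $\tilde n_i$ over the intervals of $B_i$ is the total increment of $t_i$ between the rounded endpoints. This number depends only on the type, and it is positive because $t\geq C_0r$. So $\tilde n\neq0$, and $\Phi=0$ contradicts Lemma~\ref{lem:wron}.
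\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Almost every $s$ with $\mathcal S_s\neq\emptyset$ is regular and satisfies Lemma~\ref{lem:wron}. By Theorem~\ref{thm:verify}, these parameters are covered by countably many open sets on which Theorem~\ref{thm:crit} applies. On each such set, $M$ is obtained from $\mathcal S_s$ by removing finitely many submanifolds of codimension at least two. This affects neither the components nor the invariant volume. Hence, for almost every $s$, the billiard flow is ergodic on every component of $\mathcal S_s$.
\end{proof}

\end{document}
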